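# Sharp moments and tails of polynomials on orthogonal groups, Stiefel and Grassmann manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all moments of every polynomial in the entries of a Haar orthogonal matrix, up to constants depending only on its degree. This gives matching upper and lower tail bounds on all real Stiefel and Grassmann manifolds. The proof rests on a dimension-free decoupling theorem for Haar measure and on an extension of Latała's theorem on Gaussian chaos to arbitrary isotropic subgaussian vectors, with no independence of coordinates. We also prove concentration inequalities of every order in terms of intrinsic derivatives, and show that they can be reversed for polynomials.

## 1. Introduction

Let $U$ be Haar distributed on $O(n)$, and let $\Pi$ be the projection onto the first $d$ coordinates. The first $d$ columns of $U$ are uniform on the Stiefel manifold $W_{n,d}$, and $U\Pi U^\top$ is uniform on the Grassmannian $G_{n,d}$. A polynomial of degree $k$ on either manifold is therefore a polynomial of degree at most $2k$ in $U$. The basic problem of higher order concentration on these spaces is to find the size of $\|f(U)-\mathbb Ef\|_p$ for a polynomial $f$.

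### 1.1 Notation

The Euclidean (Hilbert–Schmidt) norm of any vector, matrix or tensor is $|\cdot|$. For finite-dimensional Euclidean spaces $E_1,\dots,E_k$ and $I\subset[k]$, put $E_I=\bigotimes_{i\in I}E_i$ and $x^I=\bigotimes_{i\in I}x_i$. For $z\in E_I$ and a splitting $I=S\sqcup T$, put
$$\|z\|_{S|T}=\sup\{\langle z,u\otimes v\rangle: u\in E_S,\ v\in E_T,\ |u|,|v|\le1\}.$$
The letter $\mathcal J$ denotes a set partition. We write $a\asymp_k b$ if $a/b$ lies between two positive constants depending only on $k$. Throughout, $p\ge2$.

### 1.2 Previous results

For independent standard Gaussian vectors $G_i$, Latała [L] proved
$$\|\langle A,G_1\otimes\dots\otimes G_k\rangle\|_p\asymp_k\sum_{\mathcal J}p^{\#\mathcal J/2}\|A\|_{\mathcal J},\qquad \|A\|_{\mathcal J}=\sup_{|z_I|\le1}\Big\langle A,\bigotimes_{I\in\mathcal J}z_I\Big\rangle. \tag{1.1}$$
Adamczak and Latała [AL] obtained two-sided estimates for independent symmetric coordinates with log-concave tails when $k\le3$. Meller [Mel] recently treated all $k$, using a smoothing argument of Aden-Ali [AA]. Zhao [Z] extended these formulas to Banach space coefficients. All of these formulas are for vectors built from independent coordinates.

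For Haar measure, the general results known to me are upper bounds.

- Bobkov, Chistyakov, Götze and Sambale [BCG, BGS] treated the sphere.
- Adamczak and Wolff [AW] proved bounds of the form (1.1) under a log-Sobolev inequality. These apply to $SO(n)$.
- Ellis, Kindler, Lifshitz and Minzer [EKLM] proved hypercontractive estimates on compact Lie groups.
- Götze and Sambale [GS] treated Stiefel and Grassmann manifolds. They proved three Hanson–Wright inequalities, intrinsic bounds of order two, and bounds of every order in terms of the Euclidean derivatives of an extension of $f$.

These bounds are not sharp in general. Euclidean derivatives may be large even when $f$ is constant on the manifold, and Gaussian-type growth in $p$ may fail once $p\gg n$.

### 1.3 New results

For $\#I\ge2$ define
$$K_p(I)=\{z\in E_I:\ |z|\le\sqrt p,\ \ \|z\|_{S|T}\le1\text{ for every splitting of $I$ into nonempty }S,T\}.$$
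Let $E=\mathbb R^{n\times n}$ and $\mathcal B_p=\{z\in E:|z|\le\sqrt p,\ \|z\|_{\rm op}\le\sqrt n\}$. For $A\in E^{\otimes j}$ put
$$\mathcal N_p(A)=n^{-j/2}\max_{\mathcal J}\ \sup\Big\{\Big\langle A,\bigotimes_{I\in\mathcal J}z_I\Big\rangle:\ z_I\in\mathcal B_p\text{ if }\#I=1,\ \ z_I\in K_p(I)\text{ if }\#I\ge2\Big\},$$
where $\mathcal J$ runs over the partitions of $[j]$. With $U_1,U_2,\dots$ independent copies of $U$, put
$$\|A\|_{(p)}=\|\langle A,U_1\otimes\dots\otimes U_j\rangle\|_p .$$

Call $A=(A_{i_1a_1,\dots,i_ja_j})\in E^{\otimes j}$ *harmonic* if it is symmetric under permutations of the $j$ factors and, when $j\ge2$,
$$\sum_iA_{ia_1,ia_2,\dots}=0,\qquad \sum_aA_{i_1a,i_2a,\dots}=0 .$$
Every polynomial of degree at most $k$ has a unique expansion
$$f(U)=\mathbb Ef+\sum_{j=1}^k\langle A_j,U^{\otimes j}\rangle\qquad(U\in O(n)) \tag{1.2}$$
with harmonic $A_j$. The $A_j$ are obtained from the coefficients of $f$ by successive orthogonal projections. This classical fact is recalled in Section 6.1.

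**Theorem A.** *Let $n\ge1$, let $f$ be as in (1.2), and put $\Psi_p=\sum_{j=1}^k\mathcal N_p(A_j)$. For every $p\ge2$,*
$$\|f(U)-\mathbb Ef\|_p\ \asymp_k\ \sum_{j=1}^k\|A_j\|_{(p)}\ \asymp_k\ \Psi_p .$$
*Moreover, with $C$ depending only on $k$,*
$$\mathbb P(|f-\mathbb Ef|>C\Psi_p)\le e^{-p},\qquad \mathbb P(|f-\mathbb Ef|\ge\Psi_p/C)\ge e^{-Cp}.$$

In particular, the constants on $W_{n,d}$ and $G_{n,d}$ depend on neither $n$ nor $d$.

**Corollary 1 (the Gaussian range).** *For $2\le p\le n$,*
$$\|f(U)-\mathbb Ef\|_p\asymp_k\sum_{j=1}^kn^{-j/2}\sum_{\mathcal J}p^{\#\mathcal J/2}\|A_j\|_{\mathcal J}.$$

The example $f=U_{11}$ shows that this fails when $p/n\to\infty$.

For a finite nonnegative family $s$, let $\tau_p(s)=\sup\{\sum s_it_i:0\le t_i\le1,\ \sum t_i^2\le p\}$.

**Corollary 2 (two-sided Hanson–Wright inequality).** *Let $f(U)=\sum B_{ia,jb}U_{ia}U_{jb}$, where $B$ is a symmetric $n^2\times n^2$ matrix. Let $B^\circ$ be obtained from $B$ by taking the traceless part in $(i,j)$ and then in $(a,b)$, and let $s$ be its singular values. For all $p\ge2$,*
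$$\|f-\mathbb Ef\|_p\asymp\frac1n\Big(\sup_{x,y\in\mathcal B_p}\langle B^\circ,x\otimes y\rangle+\tau_p(s)\Big).$$
*For example, let $B_1,B_2$ be symmetric traceless $n\times n$ matrices with decreasing singular values $(\beta_i)$ and $(\gamma_i)$, extended by zeros. Then*
$$\|\operatorname{tr}(B_1UB_2U^\top)\|_p\asymp\int_0^{p/n}\beta_{\lceil t\rceil}\gamma_{\lceil t\rceil}\,dt+\frac1n\tau_p\big((\beta_i\gamma_j)_{i,j}\big).$$

The second equivalence in Theorem A is a case of a general theorem. A random vector $X$ is *$L$-subgaussian* if $\mathbb Ee^{\langle a,X\rangle}\le e^{L^2|a|^2/2}$ for all $a$, which forces $\mathbb EX=0$. It is *isotropic* if its covariance is the identity. Its centroid body $\mathcal Z_p(X)$ is the convex body with support function $a\mapsto\|\langle a,X\rangle\|_p$.

**Theorem B.** *Let $X_i\in E_i$, $i\le k$, be independent, isotropic and $L$-subgaussian. For $A\in E_{[k]}$ put*
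$$N_p(A)=\max_{\mathcal J}\ \sup\Big\{\Big\langle A,\bigotimes_{I\in\mathcal J}z_I\Big\rangle:\ z_{\{i\}}\in\mathcal Z_p(X_i),\ \ z_I\in K_p(I)\text{ if }\#I\ge2\Big\}.$$
*There is $C=C(k,L)$ such that for all $p\ge2$,*
$$C^{-1}N_p(A)\le\|\langle A,X_1\otimes\dots\otimes X_k\rangle\|_p\le C\,N_{8kp}(A).$$

If $\mathcal Z_{2p}(X_i)\subset L'\mathcal Z_p(X_i)$ for all $p$ and $i$, both sides are comparable to $N_p(A)$, with constants depending also on $L'$. This covers Gaussian vectors, random signs, subgaussian log-concave vectors and Haar matrices. The laws of the $X_i$ enter the formula only through the singleton blocks. All larger blocks range over the same universal bodies.

The last theorem concerns smooth functions. Let $n\ge3$, and let $\mathcal M\subset E$ be one of
$$\{U\Pi:U\in SO(n)\},\qquad\{U\Pi U^\top:U\in SO(n)\},$$
with its uniform measure. The first is $W_{n,d}$ padded with zero columns if $d<n$, and $SO(n)$ if $d=n$. The second is $G_{n,d}$. Let $Df:\mathcal M\to E$ be the intrinsic gradient for the metric induced by $E$, as in [GS]. Define $D^jf:\mathcal M\to E^{\otimes j}$ by applying $D$ to each entry of $D^{j-1}f$.

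**Theorem C.** *For $f\in C^k(\mathcal M)$ and $p\ge2$,*
$$\|f-\mathbb Ef\|_p\le C_k\Big(\sum_{j=1}^{k-1}\mathcal N_p(\mathbb ED^jf)+\big\|\mathcal N_p(D^kf)\big\|_p\Big). \tag{1.3}$$
*If $f$ is a polynomial of degree at most $m$, the reverse inequality holds with a constant depending only on $k$ and $m$. Inequality (1.3) also holds with the Euclidean derivatives of any $C^k$ extension of $f$ in place of $D^jf$.*

### 1.4 Method

The main new step is Lemma 2.2. It says that every event of probability $e^{-q}$ carries a measure of relative entropy at most $2q$ that satisfies a Poincaré-type inequality for multi-affine functions. The cumulant tensors of that measure lie in multiples of the bodies $K_q(I)$. The moment–cumulant formula then produces the partitions in Theorem B.

Finding a concentrated measure at a small cost in entropy is in the spirit of Austin [Au]. The link between entropy contraction and maximal correlation goes back to Ahlswede and Gács [AG]. Apart from classical facts, we use the following theorem, which builds on work of Talagrand and J. Liu.

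**Subgaussian comparison** (van Handel [vH, Theorem 1.1]). *There is a universal $c_0$ such that $\mathbb E\varphi(X)\le\mathbb E\varphi(c_0LG)$ for every $L$-subgaussian $X$ and every convex $\varphi$, where $G$ is standard Gaussian.*

## 2. The upper bound in Theorem B

In Sections 2 and 3, $C$ denotes constants depending only on $k$ and $L$, and $M=2c_0L$. Relative entropy is written $\mathrm{KL}$. If $\mu$ is an $L$-subgaussian law, the entropy inequality gives $\int\langle a,x\rangle\,d\nu\le \mathrm{KL}(\nu|\mu)+L^2|a|^2/2$. Optimizing in $a$,
$$\Big|\int x\,d\nu\Big|^2\le2L^2\,\mathrm{KL}(\nu|\mu). \tag{2.1}$$

The first lemma uses an entropic martingale coupling, an idea from the work of Hua, Song and Tudose [HST].

**Lemma 2.1.** *Every $L$-subgaussian $X$ can be coupled with a standard Gaussian $G$ so that $\mathbb E[G|X]=X/M$ and $\operatorname{Cov}(G|X)\le\mathrm{Id}$.*

*Proof.* Suppose first that $X$ takes finitely many values $x_i$, with probabilities $q_i>0$. For scalars $a_i$ and vectors $b_i$ put
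$$\Theta(a,b)=\mathbb E\log\sum_ie^{a_i+\langle b_i,G\rangle}-\sum_iq_i\big(a_i+\langle b_i,x_i\rangle/M\big).$$
Adding a common scalar to the $a_i$, or a common vector to the $b_i$, does not change $\Theta$. So we may restrict to $\sum q_ia_i=0$ and $\sum q_ib_i=0$. Then $\varphi(g)=\max_i(a_i+\langle b_i,g\rangle)$ is nonnegative, and it vanishes identically only if $(a,b)=0$. By subgaussian comparison,
$$\mathbb E\varphi(G)\ge\mathbb E\varphi(2X/M)\ge2\sum_i q_i\langle b_i,x_i\rangle/M .$$
Hence $\Theta\ge\frac12\mathbb E\varphi(G)$. By homogeneity this tends to infinity with $|(a,b)|$, so $\Theta$ has a minimizer.

At a minimizer put $\pi_i(g)=e^{a_i+\langle b_i,g\rangle}/\sum_je^{a_j+\langle b_j,g\rangle}$. The first order conditions are $\mathbb E\pi_i(G)=q_i$ and $\mathbb E[G\pi_i(G)]=q_ix_i/M$. Define the coupling by $\mathbb P(X=x_i|G)=\pi_i(G)$. Since $\pi_i$ is log-concave, the Brascamp–Lieb inequality gives $\operatorname{Cov}(G|X=x_i)\le\mathrm{Id}$.

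In general, approximate $X$ by its conditional expectations on finite $\sigma$-fields increasing to $\sigma(X)$. These are $L$-subgaussian by Jensen's inequality. Take a weak subsequential limit of their couplings. For bounded continuous $\chi\ge0$, the relations
$$\mathbb E[\chi(X)(G-X/M)]=0,\qquad \mathbb E[\chi(X)\langle a,G-X/M\rangle^2]\le|a|^2\,\mathbb E\chi(X)$$
pass to the limit by uniform integrability. ∎

A function of $(x_1,\dots,x_k)$ is *multi-affine* if it is affine in each $x_i\in E_i$. We write $\partial_S$ for the $E_S$-valued mixed derivative, taken once in each variable with index in $S$.

**Lemma 2.2.** *Let $X_1,\dots,X_k$ be independent, finitely valued and $L$-subgaussian, with joint law $\mu$. If $\mu(\Omega)\ge e^{-q}$, there is a probability measure $\rho$ on $\Omega$ with $\mathrm{KL}(\rho|\mu)\le2q$ such that every multi-affine $F$ satisfies*
$$\operatorname{Var}_\rho F\le\sum_{S\ne\emptyset}(2M)^{2\#S}\,\mathbb E_\rho|\partial_SF|^2. \tag{2.2}$$

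*Proof.* Given $X=(X_1,\dots,X_k)$, draw the $G_i$ independently from the conditional laws of Lemma 2.1. Put $W_i=G_i+\sqrt3\,G_i'$, where the $G_i'$ are fresh standard Gaussians. When $X$ has law $\rho\ll\mu$, write $\rho^W$ for the law of $W=(W_1,\dots,W_k)$.

The map $G\mapsto W/2$ is the Ornstein–Uhlenbeck transition with $e^{-t}=1/2$. By the Gaussian log-Sobolev inequality, it contracts entropy relative to Gaussian measure by the factor $e^{-2t}=1/4$. Together with data processing for $X\mapsto G$, this gives
$$\mathrm{KL}(\rho^W|\mu^W)\le\tfrac14\mathrm{KL}(\rho|\mu).$$
Choose $\rho$ to maximize the continuous function
$$\mathcal F(\rho)=\mathrm{KL}(\rho^W|\mu^W)-\tfrac12\mathrm{KL}(\rho|\mu)$$
on the simplex of probability measures on $\Omega\cap\operatorname{supp}\mu$. Then
$$-q/2\le\mathcal F(\mu(\cdot\,|\Omega))\le\mathcal F(\rho)\le-\tfrac14\mathrm{KL}(\rho|\mu),$$
which is the entropy bound.

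From now on $X$ has law $\rho$. Let $\mathbb Eu(X)=0$. For small $|t|$ the measure $(1+tu)\rho$ is a competitor, and the corresponding law of $W$ is $(1+t\,\mathbb E[u|W])\rho^W$. The second derivative of $\mathcal F$ at $t=0$ is nonpositive, that is,
$$\mathbb E\big(\mathbb E[u|W]^2\big)\le\tfrac12\mathbb Eu^2 .$$
For square integrable $\psi=\psi(W)$, take $u=\mathbb E[\psi|X]-\mathbb E\psi$. Then
$$\mathbb Eu^2=\mathbb E\big[\mathbb E[u|W](\psi-\mathbb E\psi)\big]\le\big(\tfrac12\mathbb Eu^2\cdot\operatorname{Var}\psi\big)^{1/2}.$$
Since $\operatorname{Var}\psi=\mathbb Eu^2+\mathbb E\operatorname{Var}(\psi|X)$, we obtain
$$\operatorname{Var}\mathbb E[\psi|X]\le\mathbb E\operatorname{Var}(\psi|X). \tag{2.3}$$

Take $\psi=F(MW)$. Given $X$, we have $MW_i=X_i+\xi_i$, where the $\xi_i$ are independent and centered, with covariance at most $4M^2\,\mathrm{Id}$. The terms of
$$\psi=F(X)+\sum_{S\ne\emptyset}\langle\partial_SF(X),\xi^S\rangle$$
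are conditionally orthogonal. Thus $\mathbb E[\psi|X]=F(X)$, and (2.3) gives (2.2). ∎

Let $\Lambda(\theta)=\log\mathbb E_\rho\exp\sum_i\langle\theta_i,X_i\rangle$. The joint cumulant tensors of $\rho$ are $\kappa_I=\partial_I\Lambda(0)\in E_I$.

**Lemma 2.3.** *For the measure of Lemma 2.2, $\kappa_I\in C\,K_q(I)$ whenever $\#I\ge2$.*

*Proof.* Define the multi-affine Appell tensors
$$w_S(x)=\partial_S^\theta\big|_{\theta=0}\,e^{\langle\theta,x\rangle-\Lambda(\theta)}\in E_S .$$
The tensor $w_S$ depends only on $(x_i)_{i\in S}$. We have $w_\emptyset=1$, and $\mathbb E_\rho w_S=0$ for $S\ne\emptyset$. For $B\in E_S$ and $T\subset S$, the derivative $\partial_T\langle B,w_S\rangle$ is the contraction of $B$ with $w_{S\setminus T}$. So (2.2) and induction on $\#S$, applied to the slices of $B$, give
$$\mathbb E_\rho\langle B,w_S\rangle^2\le C|B|^2. \tag{2.4}$$

Let $S,T$ be disjoint and nonempty. Apply $\partial_S^\theta\partial_T^\eta$ at zero to
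$$\mathbb E_\rho\big[e^{\langle\theta,X\rangle-\Lambda(\theta)}e^{\langle\eta,X\rangle-\Lambda(\eta)}\big]=e^{\Lambda(\theta+\eta)-\Lambda(\theta)-\Lambda(\eta)}.$$
This gives
$$\mathbb E_\rho[w_S\otimes w_T]=\sum_{\mathcal J}\bigotimes_{J\in\mathcal J}\kappa_J, \tag{2.5}$$
where the sum is over the partitions of $S\cup T$ in which every block meets both $S$ and $T$. By (2.4) and Cauchy–Schwarz, the left side has $\|\cdot\|_{S|T}$ norm at most $C$. Also
$$\Big\|\bigotimes_J\kappa_J\Big\|_{S|T}=\prod_J\|\kappa_J\|_{J\cap S|J\cap T}.$$
Isolating the one-block partition and inducting on $\#(S\cup T)$ gives $\|\kappa_{S\cup T}\|_{S|T}\le C$.

For the Euclidean norm take $T=\{i\}$. Only one partition occurs in (2.5), so
$$\kappa_{S\cup\{i\}}=\mathbb E_\rho[w_S\otimes y],\qquad y=\mathbb E_\rho[X_i\,|\,(X_j)_{j\in S}].$$
By (2.1) and the chain rule for entropy, $\mathbb E_\rho|y|^2\le2L^2\mathrm{KL}(\rho|\mu)\le4L^2q$. By (2.4) and Cauchy–Schwarz, $\langle B,\kappa_{S\cup\{i\}}\rangle\le C|B|\sqrt q$ for every $B$. ∎

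**Proof of the upper bound.** Write $A(X)=\langle A,X^{[k]}\rangle$. Let $q\ge r\ge2$, and suppose that $\mathbb P(A(X)>t)>e^{-q}$. The same inequality holds for sufficiently fine finitely valued conditional expectations $\tilde X_i$ of the $X_i$. Let $\mu$ be their joint law. Apply Lemma 2.2, which does not require isotropy, to $\Omega=\{x:A(x)>t\}$. The moment–cumulant formula gives
$$t<\mathbb E_\rho A=\sum_{\mathcal J}\Big\langle A,\bigotimes_{I\in\mathcal J}\kappa_I\Big\rangle. \tag{2.6}$$
For $\#I\ge2$, Lemma 2.3 gives $\kappa_I\in C\sqrt{q/r}\,K_r(I)$.

For a singleton, fix $a\in E_i$. By (2.2) and Chebyshev's inequality, the event
$$\mathcal E=\{x:\ \langle a,x_i\rangle\ge\langle a,\kappa_{\{i\}}\rangle-4M|a|\}$$
has $\rho(\mathcal E)\ge3/4$. Since $\rho(\mathcal E)\log(1/\mu(\mathcal E))\le\mathrm{KL}(\rho|\mu)+\log2$, we have $\mu(\mathcal E)\ge e^{-4q}$. Markov's inequality, Jensen's inequality and the isotropy of $X_i$ give
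$$\langle a,\kappa_{\{i\}}\rangle\le4M|a|+e^{4q/r}\|\langle a,\tilde X_i\rangle\|_r\le Ce^{4q/r}\|\langle a,X_i\rangle\|_r .$$
Thus $\kappa_{\{i\}}\in Ce^{4q/r}\mathcal Z_r(X_i)$, and (2.6) yields $t<Ce^{4kq/r}N_r(A)$.

Applying this to $\pm A$, we have proved
$$\mathbb P\big(|A(X)|>Ce^{4kq/r}N_r(A)\big)\le2e^{-q}\qquad(q\ge r).$$
For $r=8kp$ this reads $\mathbb P(|A(X)|>CuN_r(A))\le2u^{-2p}$ for all $u\ge e^{4k}$. Integration gives $\|A(X)\|_p\le CN_{8kp}(A)$. ∎

## 3. The lower bound in Theorem B

It suffices to prove that, for $\#I\ge2$ and $B\in E_I$,
$$\sup_{z\in K_p(I)}\langle B,z\rangle\le C\|\langle B,X^I\rangle\|_p. \tag{3.1}$$
Indeed, the analogous statement for singletons is the definition of $\mathcal Z_p$. Applying these inequalities conditionally, one block at a time, gives $N_p(A)\le C\|A(X)\|_p$.

Take independent pairs $(X_i,G_i)$ as in Lemma 2.1. Isotropy implies $L,M\ge1$.

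### 3.1 Blocks of size two

Let $I=\{1,2\}$, and regard $z\in K_p(I)$ as an operator $E_2\to E_1$. For $0<t\le1/2$, let $\ell_t(G_1,G_2)$ be the density under which $G_1,G_2$ are jointly Gaussian, each standard, with cross-covariance $tz$. Write $\mathbb E_t=\mathbb E[\ell_t\,\cdot\,]$. A Gaussian integral gives
$$\mathbb E\ell_t^2=\det(\mathrm{Id}-t^2zz^\top)^{-1}\le e^{p}.$$
By interpolation between $L^1$ and $L^2$, $\|\ell_t\|_{p/(p-1)}\le e$.

Define normalized Hermite tensors $h_m$ by $e^{\langle\theta,g\rangle-|\theta|^2/2}=\sum_m\langle\theta^{\otimes m},h_m(g)\rangle/\sqrt{m!}$. Expand
$$\mathbb E[X_i|G_i]=\sum_{m\ge1}\Phi_{i,m}h_m(G_i),\qquad\Phi_{i,m}=\mathbb E[X_i\otimes h_m(G_i)]:E_i^{\otimes m}\to E_i .$$
Isotropy and Bessel's inequality give $\|\Phi_{i,m}\|_{\rm op}\le1$. The coupling gives $\Phi_{i,1}=\mathrm{Id}/M$. The generating function gives Mehler's formula $\mathbb E_t[h_m(G_1)|G_2]=(tz)^{\otimes m}h_m(G_2)$. Hence
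$$\mathbb E_t[X_1\otimes X_2]=\frac{t}{M^2}\,z+\sum_{m\ge2}t^mz_m,\qquad z_m=\Phi_{1,m}z^{\otimes m}\Phi_{2,m}^\top . \tag{3.2}$$
Clearly $\|z_m\|_{\rm op}\le1$. By (2.1), data processing and Jensen's inequality,
$$\sum_mt^{2m}|\Phi_{1,m}z^{\otimes m}|^2=\mathbb E_t\big|\mathbb E_t[X_1|G_2]\big|^2\le2L^2\,\mathbb E[\ell_t\log\ell_t]\le2L^2\log\mathbb E\ell_t^2\le2L^2p .$$
Taking $t=1/2$ here shows that $z_m\in2^{m+1}L\,K_p(I)$.

Let $s$ be the left side of (3.1), and let $z$ attain it. Pair (3.2) with $B$ and use Hölder's inequality. For $t\le1/4$ this gives
$$\frac{t}{M^2}\,s\le e\,\|\langle B,X_1\otimes X_2\rangle\|_p+16Lt^2s .$$
The choice $t=1/(32LM^2)$ proves (3.1).

### 3.2 Larger blocks

We use truncation of singular values, in the manner of Haagerup and Musat [HM]. Let $I=\{1,2\}\sqcup S$. Let $K'\supset K_p(I)$ consist of the $z$ with $|z|\le\sqrt p$ and with norm at most $1$ for each splitting that separates $1$ from $2$. Fix $z\in K'$, and let $Z:E_2\to E_1$ be the random matrix obtained by contracting $z$ with $X^S$.

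We claim that for $T\subset S$ and $v\in E_2\otimes E_T$,
$$\mathbb E|Z\,v(X^T)|^2\le C|v|^2, \tag{3.3}$$
where $v(X^T)\in E_2$ is the contraction of $v$ with $X^T=\bigotimes_{i\in T}X_i$.

The vector $Zv(X^T)$ is multilinear in $X_i\otimes X_i$, $i\in T$, and in $X_i$, $i\in S\setminus T$. Write
$$X_i\otimes X_i=M^2(Y_i+\Sigma_i),\qquad Y_i=\mathbb E[G_i\otimes G_i-\mathrm{Id}\,|X_i],\qquad \Sigma_i=\mathrm{Id}-\operatorname{Cov}(G_i|X_i).$$
Here $0\le\Sigma_i\le\mathrm{Id}$, and $\mathbb E\langle b,Y_i\rangle^2\le2|b|^2$ for all $b$. Expand, and consider the term with $\Sigma_i$ for $i\in R$ and $Y_i$ for $i\in T\setminus R$. Condition on $(X_i)_{i\in R}$. The term is then a multilinear map of independent vectors whose second moment operators are at most $2\,\mathrm{Id}$. Its coefficient tensor is the contraction of $z$ with $(\bigotimes_{i\in R}\Sigma_i)v$ over the slots $\{2\}\cup R$. Since $z\in K'$, this tensor has Euclidean norm at most $|v|$. This proves (3.3).

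The same estimate holds for $Z^\top$. Applying (3.3) with $T=S$ to each row of $Z$ also gives $\mathbb E|ZZ^\top|^2\le C|z|^2$.

Write $Z=Z'+Z''$, where $Z'$ is obtained by capping the singular values of $Z$ at a level $\lambda$. Put $z''=\mathbb E[Z''\otimes X^S]$. Since $(\sigma-\lambda)_+\le\sigma^2/\lambda$ for $\sigma\ge0$, the singular value decomposition gives
$$|Z''|\le\lambda^{-1}|ZZ^\top|,\qquad|\langle a,Z''b\rangle|\le\lambda^{-1}|Z^\top a|\,|Zb| .$$
By Bessel's inequality, $|z''|^2\le\mathbb E|Z''|^2\le Cp/\lambda^2$. For $u\in E_1\otimes E_{S\setminus T}$ and $v\in E_2\otimes E_T$, (3.3) gives
$$\langle z'',u\otimes v\rangle=\mathbb E\langle u(X^{S\setminus T}),Z''v(X^T)\rangle\le C\lambda^{-1}|u||v| .$$
So we can fix $\lambda=\lambda(k,L)$ such that $z''\in\frac12K'$.

Finally, $Z'\in(\lambda+|Z|/\sqrt p)\,K_p(\{1,2\})$ and $\mathbb E|Z|^2\le p$. Use isotropy, then Section 3.1 conditionally on $(X_i)_{i\in S}$, then Cauchy–Schwarz:
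$$\langle B,z\rangle=\mathbb E\langle B(X^S),Z'\rangle+\langle B,z''\rangle\le C(\lambda+1)\|\langle B,X^I\rangle\|_p+\tfrac12\sup_{y\in K'}\langle B,y\rangle .$$
Taking the supremum over $z\in K'$ proves (3.1), and with it Theorem B. ∎

## 4. Multilinear forms in Haar matrices

For a matrix $B\in E$, duality gives
$$\mathcal N_p(B)=\inf_{B=B'+B''}\Big(\sqrt{p/n}\,|B'|+\|B''\|_{S_1}\Big), \tag{4.1}$$
where $\|\cdot\|_{S_1}$ is the trace norm. This norm depends only on the singular values of $B$. It does not increase when $B$ is multiplied on either side by a contraction.

**Proposition 4.1.** *For all $A\in E^{\otimes j}$, $\|A\|_{(p)}\asymp_j\mathcal N_p(A)$.*

*Proof.* The vector $X=\sqrt n\,U\in E$ is isotropic. A standard Gaussian matrix has polar decomposition $G=U\Sigma$, with $U$ Haar and independent of $\Sigma$, and $\mathbb E\Sigma=\alpha\sqrt n\,\mathrm{Id}$ for a scalar $\alpha$. Since $\mathbb E\operatorname{tr}\Sigma^2=n^2$ and $\mathbb E\operatorname{tr}\Sigma^4\le3n^3$, Hölder's inequality gives $\alpha\ge1/\sqrt3$. As $\mathbb E[G|U]=\alpha X$, Jensen's inequality shows that $X$ is $\sqrt3$-subgaussian.

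Also $|\langle B,U\rangle|\le\|B\|_{S_1}$. So (4.1) gives $\mathcal Z_p(X)\subset C\mathcal B_p$ with $C$ universal.

For the converse let $Y=G\,\mathbf 1\{\|G\|_{\rm op}\le5\sqrt n\}$. It has the same law as $U_1Y$ with $U_1$ independent of $Y$. Every contraction is a convex combination of orthogonal matrices, so
$$\|\langle B,Y\rangle\|_p\le5\|\langle B,X\rangle\|_p .$$
Since $\mathbb E\|G\|_{\rm op}\le2\sqrt n$, the set $\Omega=\{g:\|g\|_{\rm op}\le4\sqrt n,\ \langle B,g\rangle\ge0\}$ has Gaussian measure at least $1/4$. For $z\in\mathcal B_p$, a change of variables and Cauchy–Schwarz give
$$\mathbb P(G\in z+\Omega)\ge e^{-|z|^2}\,\mathbb P(G\in\Omega)^2\ge e^{-p}/16 .$$
On this event $\langle B,Y\rangle\ge\langle B,z\rangle$. Thus $\langle B,z\rangle\le20e\|\langle B,X\rangle\|_p$, that is, $\mathcal B_p\subset20e\,\mathcal Z_p(X)$.

Now apply Theorem B. Replacing $p$ by $cp$ with $c\ge1$ enlarges $\mathcal B_p$ and $K_p(I)$ by at most a factor $\sqrt c$, so
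$$\mathcal N_{cp}(A)\le c^{j/2}\mathcal N_p(A). \tag{4.2}$$
This completes the proof. ∎

## 5. Proof of Theorem C

The first half of the next lemma adapts the Maurey–Pisier rotation argument [P].

**Lemma 5.1.** *Let $x$ be uniform on $\mathcal M$ and independent of $U_1$. For $f\in C^1(\mathcal M)$,*
$$\|f-\mathbb Ef\|_p\le C\|\langle Df(x),U_1\rangle\|_p. \tag{5.1}$$
*If $f$ is a polynomial of degree at most $m$, then*
$$\|\langle Df(x),U_1\rangle\|_p\le Cm\|f\|_p. \tag{5.2}$$
*The constant $C$ is universal.*

*Proof.* First let $\mathcal M=SO(n)$. Let $V$ be Haar on $SO(n)$ and independent of $x$, and let $H$ be its principal logarithm. Then $H$ is skew-symmetric, $\|H\|_{\rm op}\le\pi$, and the law of $H$ is invariant under conjugation.

For fixed $H$ and $B$, the function $O\mapsto\langle B,OHO^\top\rangle$ on $SO(n)$ is $2\pi|B|$-Lipschitz. It has mean zero, because for $n\ge3$ no nonzero skew matrix commutes with $SO(n)$. By concentration on $SO(n)$, a centered $1$-Lipschitz function has $L^p$ norm at most $C\sqrt{p/n}$ [Mec, Chapter 5]. Also $|\langle B,H\rangle|\le\pi\|B\|_{S_1}$. Hence, by (4.1),
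$$\|\langle B,H\rangle\|_p\le C\mathcal N_p(B).$$
The pair $(xe^{tH},H)$ has the same law for every $t$, and $xe^H$ is independent of $x$. Differentiating along $xe^{tH}$ for $0\le t\le1$,
$$\|f-\mathbb Ef\|_p\le\|f(xe^H)-f(x)\|_p\le\|\langle x^\top Df(x),H\rangle\|_p\le C\|\mathcal N_p(Df(x))\|_p .$$
Proposition 4.1 gives (5.1).

For (5.2), fix a skew matrix $H$ with $\|H\|_{\rm op}\le1$ and a function $h$ with $\|h\|_{p/(p-1)}\le1$. The function $t\mapsto\mathbb E[h(x)f(xe^{tH})]$ is an exponential sum with frequencies in $[-m,m]$, bounded on $\mathbb R$ by $\|f\|_p$. By Bernstein's inequality, its derivative at $0$ is at most $m\|f\|_p$. Hence
$$\|\langle x^\top Df(x),H\rangle\|_p\le m\|f\|_p .$$
Since $x^\top Df(x)$ is skew, $\langle Df(x),U_1\rangle$ has the same law as $\langle x^\top Df(x),(U_1-U_1^\top)/2\rangle$. Conditioning on $U_1$ proves (5.2).

For the other manifolds, lift $f$ to $\tilde f$ on $SO(n)$. By Proposition 4.1, it suffices to show that $\mathcal N_p(D\tilde f)$ and $\mathcal N_p(Df)$ agree within a factor $2$ at corresponding points. By invariance we may work at the identity. In the Stiefel case,
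$$Df=\begin{pmatrix}a&0\\b&0\end{pmatrix}\quad(a^\top=-a),\qquad D\tilde f=\begin{pmatrix}a&-b^\top/2\\b/2&0\end{pmatrix}.$$
So $D\tilde f$ is the skew part of $Df$, and $Df=(2\,\mathrm{Id}-\Pi)\,D\tilde f\,\Pi$. In the Grassmann case,
$$Df=\begin{pmatrix}0&b^\top\\b&0\end{pmatrix},\qquad D\tilde f=\begin{pmatrix}0&-b^\top\\b&0\end{pmatrix},$$
and these have the same singular values. ∎

**Proof of Theorem C.** Put $g_0=f-\mathbb Ef$ and $g_j=\langle D^jf(x),U_1\otimes\dots\otimes U_j\rangle$. Applying (5.1) conditionally on $U_1,\dots,U_j$ gives
$$\|g_0\|_p\le C\|g_1\|_p,\qquad\|g_j\|_p\le\|\mathbb ED^jf\|_{(p)}+C\|g_{j+1}\|_p\quad(1\le j<k).$$
Iterating and using Proposition 4.1 proves (1.3).

The orthogonal projection of $E$ onto the tangent space at $x$ is
$$B\mapsto\big(B-\tfrac12xx^\top B-\tfrac12xB^\top x\big)\Pi\qquad\text{or}\qquad B\mapsto xB_s(\mathrm{Id}-x)+(\mathrm{Id}-x)B_sx$$
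in the Stiefel and Grassmann cases respectively, where $B_s=(B+B^\top)/2$. Each increases $\mathcal N_p$ by at most a factor $2$. So (5.1) also holds with the Euclidean gradient of an extension, and the same iteration gives the Euclidean form of (1.3).

These formulas also show that $D$ raises the degree of a polynomial by at most one. If $f$ has degree at most $m$, then (5.2) gives $\|g_{j+1}\|_p\le C(m+j)\|g_j\|_p$. Jensen's inequality gives $\|\mathbb ED^jf\|_{(p)}\le\|g_j\|_p$. With Proposition 4.1, this proves the reverse inequality. ∎

## 6. Proof of Theorem A

### 6.1 The harmonic expansion

Identify $E^{\otimes k}$ with the operators on $(\mathbb R^n)^{\otimes k}$ through the Kronecker product. For a pairing $\pi$ of the $2k$ row and column indices, let $\Delta_\pi\in E^{\otimes k}$ be the corresponding product of Kronecker deltas. The pairings that match each row index with a column index are the permutations $\pi\in S_k$.

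We use the first fundamental theorem for $O(n)$ [GW]: invariant tensors are spanned by products of Kronecker deltas. In particular, the $\Delta_\pi$ span the commutant of $\{U^{\otimes k}:U\in O(n)\}$. A harmonic $A\in E^{\otimes k}$ commutes with $\Delta_\pi$ for $\pi\in S_k$, and
$$\Delta_\pi A=A\Delta_\pi=0\qquad\text{for }\pi\notin S_k. \tag{6.1}$$

*Existence of (1.2).* Let $A_k$ be the orthogonal projection of the leading symmetric tensor of $f$ onto the harmonic tensors. The remaining part of that tensor gives a sum of multiples of entries of $U^\top U$ and $UU^\top$. On $O(n)$ this equals a polynomial of degree at most $k-2$. Induct on the degree.

*Orthogonality and uniqueness.* The operator $\mathbb EU^{\otimes(k+j)}$ is the projection onto the invariant tensors. If $j<k$, every pairing of $k+j$ indices joins two of the first $k$. Hence $\langle A_k,U^{\otimes k}\rangle$ is orthogonal to all polynomials of lower degree. In particular it has mean zero when $k\ge1$.

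If an expansion vanishes on $O(n)$, each of its terms therefore vanishes. Then $A_k$ is orthogonal to every $U^{\otimes k}$. But $A_k$ commutes with every $\Delta_\pi$, so by the double commutant theorem it lies in the span of the $U^{\otimes k}$. Thus $A_k=0$, and likewise for the lower terms.

### 6.2 Decoupling from above

Let $n>\max(k,2)$. We claim that for harmonic $A\in E^{\otimes k}$,
$$\|\langle A,U^{\otimes k}\rangle\|_p\le C_k\|A\|_{(p)}. \tag{6.2}$$
Put $F(x)=\langle A,x^{\otimes k}\rangle$. For $0\le j<k$, the entries of the Euclidean derivative $\nabla^jF$ are given by harmonic tensors of positive order. So they have mean zero on $O(n)$.

They also have mean zero on $SO(n)$. Indeed, a monomial of degree less than $n$ omits some column, and changing the sign of that column exchanges the two components of $O(n)$.

Since $\nabla^kF=k!A$, the Euclidean form of (1.3) and Proposition 4.1 prove (6.2) on $SO(n)$. For the other component, compose $F$ with left multiplication by a reflection. This preserves harmonicity and $\|\cdot\|_{(p)}$.

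### 6.3 Decoupling from below

**Lemma 6.1.** *There is $n_0(k)$ such that, for $n\ge n_0(k)$ and $f$ as in (1.2), $\|A_k\|_{(p)}\le C_k\|f\|_p$.*

*Proof.* Write $A=A_k$ and $F(x)=\langle A,x^{\otimes k}\rangle$, and extend $\langle\cdot,\cdot\rangle$ bilinearly to complex tensors.

*Step 1: isolating the top degree.* Let $m=\lfloor n/2\rfloor$, and let $J$ be the $n\times m$ matrix with columns $(e_{2l-1}+\mathrm i\,e_{2l})/\sqrt2$. Then $P=JJ^*$ is a Hermitian projection of rank $m$ with $P\bar P=0$. For a unitary $m\times m$ matrix $W$,
$$R(W)=JWJ^*+\overline{JWJ^*}+(\mathrm{Id}-P-\bar P)\in O(n).$$
Let $O,O'$ be independent and Haar on $O(n)$. The coefficient of $e^{\mathrm ik\theta}$ in the trigonometric polynomial $\theta\mapsto f(OR(e^{\mathrm i\theta}W)O')$ is $F(OJWJ^*O')$. Minkowski's inequality gives
$$\|F(OJWJ^*O')\|_p\le\|f\|_p. \tag{6.3}$$

This extends to every contraction $W$. Write $W=W'\operatorname{diag}(s)W''$ with $W',W''$ unitary. The expression is a holomorphic polynomial in $s$, so it is a Poisson average of its values on the torus, where (6.3) applies.

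*Step 2: polarization.* With independent random signs $\varepsilon_l$,
$$\langle A,x_1\otimes\dots\otimes x_k\rangle=\frac{k^k}{k!}\,\mathbb E_\varepsilon\Big[\varepsilon_1\cdots\varepsilon_k\,F\Big(\frac1k\sum_l\varepsilon_lx_l\Big)\Big].$$
So for any contractions $W_1,\dots,W_k$,
$$\Big\|\Big\langle A,\bigotimes_lOJW_lJ^*O'\Big\rangle\Big\|_p\le e^k\|f\|_p .$$
Take $W_l=J^*V_lJ$ with fresh independent Haar matrices $V_l\in O(n)$. The matrices $U_l=OV_lO'$ are independent, Haar, and independent of $(O,O')$. Moreover $OJW_lJ^*O'=QU_lQ'$, where $Q=OPO^\top$ and $Q'=O'^\top PO'$.

Put $\Gamma=\mathbb EQ^{\otimes k}$. It is Hermitian. It is also real, because $\bar P$ is conjugate to $P$ by a diagonal sign matrix. Averaging over $O,O'$ gives
$$\|\Gamma A\Gamma\|_{(p)}\le e^k\|f\|_p. \tag{6.4}$$
It remains to remove $\Gamma$ at a cost independent of $n$.

*Step 3: the coefficients of $\Gamma$.* We use the metric on pairings familiar from the Weingarten calculus [CS]. If the union of two pairings $\sigma,\pi$ has $c$ loops, put $\delta(\sigma,\pi)=k-c$. Then $\langle\Delta_\sigma,\Delta_\pi\rangle=n^{k-\delta(\sigma,\pi)}$. The function $\delta$ is half the transposition distance between $\sigma$ and $\pi$, viewed as involutions of $2k$ points, so it is a metric. Put $\ell(\pi)=\delta(\pi,\mathrm{id})$. For $\pi\in S_k$ this is the least number of transpositions with product $\pi$.

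Since $\Gamma$ commutes with every $U^{\otimes k}$, we can write $\Gamma=\sum_\pi c_\pi n^{-\ell(\pi)}\Delta_\pi$. For each pairing $\sigma$,
$$n^{\ell(\sigma)-k}\langle\Delta_\sigma,\Gamma\rangle=\sum_\pi n^{\ell(\sigma)-\ell(\pi)-\delta(\sigma,\pi)}c_\pi. \tag{6.5}$$
The number $\langle\Delta_\sigma,Q^{\otimes k}\rangle$ is a product of $k-\ell(\sigma)$ traces of words in the contractions $Q,Q^\top$. So the left side of (6.5) has modulus at most $1$.

On the right, all exponents are nonpositive by the triangle inequality. Hence the matrix of this linear system converges as $n\to\infty$. The limit has ones on the diagonal, and an off-diagonal entry can be nonzero only if $\ell(\pi)<\ell(\sigma)$. The limit is therefore invertible, and $|c_\pi|\le C_k$ for large $n$. The equation for $\sigma=\mathrm{id}$ then gives
$$c_{\rm id}=(m/n)^k+O_k(n^{-2})\ge3^{-k}\qquad\text{for large }n.$$

*Step 4: inversion.* Let the group algebra $\mathbb R[S_k]$ act through the permutation operators $\Delta_\pi$. By (6.1),
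$$\Gamma A\Gamma=\Gamma_0A\Gamma_0,\qquad\Gamma_0=\sum_{\pi\in S_k}c_\pi n^{-\ell(\pi)}\pi .$$
Give $\mathbb R[S_k]$ the submultiplicative norm $\|\sum a_\pi\pi\|_*=\sum|a_\pi|n^{\ell(\pi)}$.

For $V$ Haar on $O(n)$, the operator $\mathbb E[V\otimes V^\top]$ is $1/n$ times the swap of the two factors. Multiplying a tensor on either side by a tensor product of orthogonal matrices preserves $\|\cdot\|_{(p)}$. Hence multiplication by a transposition, on either side, increases $\|\cdot\|_{(p)}$ by at most a factor $n$. It follows that
$$\|aBb\|_{(p)}\le\|a\|_*\|b\|_*\|B\|_{(p)}\qquad(a,b\in\mathbb R[S_k],\ B\in E^{\otimes k}). \tag{6.6}$$

Write $\Gamma_0=c_{\rm id}(1-r)$. Then $\|r\|_*\le C_k$, and every coefficient of $r$ is $O_k(1/n)$. Every coefficient of $r^k$ is thus $O_k(n^{-k})$. Since $\ell\le k-1$ on $S_k$, we get $\|r^k\|_*\le C_k/n\le1/2$ for large $n$. Therefore
$$\Gamma_0^{-1}=c_{\rm id}^{-1}(1+r+\dots+r^{k-1})\sum_{l\ge0}r^{kl}$$
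exists and satisfies $\|\Gamma_0^{-1}\|_*\le C_k$. Now (6.6) and (6.4) give $\|A\|_{(p)}\le C_k\|f\|_p$. ∎

### 6.4 Conclusion

**Proof of Theorem A.** We may assume $\mathbb Ef=0$. Suppose first that $n$ exceeds a threshold depending only on $k$. Then (6.2) gives $\|f\|_p\le C_k\sum_j\|A_j\|_{(p)}$.

Conversely, Lemma 6.1 gives $\|A_k\|_{(p)}\le C_k\|f\|_p$. By (6.2), the polynomial $f-\langle A_k,U^{\otimes k}\rangle$ then has $L^p$ norm at most $C_k\|f\|_p$. Induction on the degree bounds every $\|A_j\|_{(p)}$ by $C_k\|f\|_p$.

For each of the finitely many remaining $n$, both $\|f\|_p$ and $\sum_j\|A_j\|_{(p)}$ are norms on the finite-dimensional space of centered polynomial functions of degree at most $k$. Each lies between its versions for $p=2$ and $p=\infty$. So they are equivalent, uniformly in $p$.

This proves the first equivalence, and Proposition 4.1 gives the second. The upper tail bound is Markov's inequality. By (4.2), $\|f\|_{2p}\le C_k\|f\|_p$. The Paley–Zygmund inequality applied to $|f|^p$ then gives the lower tail bound. ∎

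**Proof of Corollary 1.** For $p\le n$, the body $\mathcal B_p$ is the Euclidean ball of radius $\sqrt p$. This is comparable to $\mathcal Z_p(G)$ for a standard Gaussian $G\in E$. Theorem B gives
$$n^{j/2}\mathcal N_p(A_j)\asymp_j\|\langle A_j,G_1\otimes\dots\otimes G_j\rangle\|_p .$$
Now use (1.1) and Theorem A. ∎

**Proof of Corollary 2.** In the operator picture of Section 6.1, let $\omega$ be the orthogonal projection of $\mathbb R^n\otimes\mathbb R^n$ onto the span of $\sum_ie_i\otimes e_i$. Then
$$U\otimes U=\omega+(1-\omega)(U\otimes U)(1-\omega).$$
Hence $A_1=0$ and $A_2=(1-\omega)B(1-\omega)=B^\circ$. The two partitions of $\{1,2\}$ give the two terms, the second by von Neumann's trace inequality.

In the example, $B^\circ_{ia,jb}=(B_1)_{ij}(B_2)_{ab}$ has singular values $\beta_i\gamma_j$. By Horn's inequality for the singular values of a product,
$$\langle B^\circ,x\otimes y\rangle=\operatorname{tr}(x^\top B_1yB_2)\le\sum_i\beta_i\gamma_i\,s_i(x)s_i(y).$$
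Equality holds when the singular vectors of $x$ and $y$ are suitably signed eigenvectors of $B_1$ and $B_2$. For $x,y\in\mathcal B_p$, the numbers $t_i=s_i(x)s_i(y)/n$ range over all decreasing sequences in $[0,1]$ with sum at most $p/n$. Maximizing $\sum\beta_i\gamma_it_i$ gives the integral. ∎
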